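# Exotic four-manifolds with cyclic fundamental group of any even order, and infinitely many smoothings of a nonorientable four-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bais and Torres constructed irreducible exotic four-manifolds with fundamental group $\mathbb Z/2p$ for odd $p$, as well as exotic pairs of nonorientable four-manifolds. We give a different cut-and-paste operation that works for every $p$. It shows that every closed oriented smooth four-manifold with cyclic fundamental group of even order, odd intersection form and nonzero signature has infinitely many smooth structures. This includes all definite ones with $b_2>0$. We also construct a closed nonorientable aspherical four-manifold with infinitely many smooth structures, answering a question of Baykur.

## 1. Known results and new results

### Cyclic fundamental groups

Let $L_n$ be the spun lens space, a rational homology four-sphere with $\pi_1=\mathbb Z/n$. Put
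$$R_{a,b}(n)=L_n\#\,a\,\mathbb{CP}^2\#\,b\,\overline{\mathbb{CP}}{}^2 .$$
By Donaldson's theorem and Hambleton–Kreck [HK, Theorem C], a closed oriented smooth four-manifold with $\pi_1=\mathbb Z/n$, odd intersection form and $(b^+,b^-)=(a,b)$ is homeomorphic to $R_{a,b}(n)$. Orient it so that $a\le b$. The difficult case is $a$ even, where the Seiberg–Witten invariants vanish. The best previous results are the following.

- For $n=2$, Levine–Lidman–Piccirillo [LLP] found an exotic $R_{0,4}(2)$. Stipsicz–Szabó [SS] found infinitely many smooth structures on $R_{0,b}(2)$ for every $b\ge1$.
- For $n\equiv2\pmod4$, Baykur–Stipsicz–Szabó [BSS] found infinitely many smooth structures on $R_{a,b}(n)$ unless $a=b\le7$.
- For $n\equiv2\pmod4$, Bais–Torres [BT], using [AM, BSS, SS], found an irreducible smooth structure when $a>0$ is even and $a\le b\le5a+4$, again excluding $a=b\le7$.
- For $4\mid n$, Ladu–Tagliente [LT] found infinitely many smooth structures when $a\ge15$. Their examples of nonzero signature are blow-ups.

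**Theorem A.** *Let $n\ge2$ be any even integer, and let $0\le a<b$ with $a$ even. Then $R_{a,b}(n)$ has infinitely many pairwise nondiffeomorphic smooth structures. Infinitely many of them are irreducible if $a\ge2$ and $b\le5a+4$, or if $a=0$ and $b\le2$.*

**Corollary B.** *Every closed oriented smooth four-manifold with finite cyclic fundamental group of even order, odd intersection form and nonzero signature has infinitely many smooth structures. In particular, this holds for every definite one with $b_2>0$.*

In nonzero signature, this removes the hypothesis "$p$ odd" from the definite and irreducible existence theorems of [BT], and the hypothesis $a\ge15$ from [LT]. To my knowledge, these are the first exotic definite four-manifolds with $\pi_1=\mathbb Z/4m$, and they start at $b_2=1$. We prove nothing new here for signature zero, even forms or odd $n$.

### Nonorientable manifolds

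The nonorientable examples of [BT], like the classical ones, come in pairs. Baykur [B] recently used the reflection construction of Davis–Hayden–Huang–Ruberman–Sunukjian [DHHRS] to find, for each $N$, a closed nonorientable aspherical four-manifold with at least $N$ smooth structures. The manifold depends on $N$. He asks whether any closed nonorientable four-manifold has infinitely many [B, Question 7], and explains why his minimal genus argument cannot give this.

**Theorem C.** *There is a closed nonorientable aspherical topological four-manifold with infinitely many pairwise nondiffeomorphic smooth structures. Their orientation double covers are also pairwise nondiffeomorphic.*

Both theorems rest on one observation. Seiberg–Witten invariants are affine in the parameter of a torus surgery. If the adjunction inequality makes them vanish at parameter $0$, they are proportional to the parameter. In Theorem A the parameter is $n/2$. In Theorem C the proportionality gives a divisibility obstruction to embeddings.

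## 2. Tools

For $b^+(Y)>1$, let $SW_Y$ be the usual Seiberg–Witten invariant. For $b^+(Y)=1$ and $b_1(Y)=0$, it is taken in one of the two chambers, specified by a class of positive square. Let $\|Y\|$ be the maximum of $|SW_Y|$ over all spin$^c$ structures and chambers. By the wall-crossing formula it is finite, and it is an oriented diffeomorphism invariant. We use the following facts; see [GS] and [BSS, §2] for background.

**(T1) Adjunction.** If $b^+(Y)>1$ and $SW_Y(\mathfrak s)\ne0$, then $c_1(\mathfrak s)$ vanishes on every embedded torus of square zero.

**(T2) Connected sums** [FS1, KMT]. Let $Y=Y'\#N$ with $b^+(Y')>0$ and $b_1(N)=0$.

- If $b^+(N)>0$, then $SW_Y=0$.
- If $b^+(N)=0$, then the form of $N$ is diagonal and $\|Y\|\ge\|Y'\|$. If $N$ is also simply connected, $SW_Y$ is invariant under reflection in any class of $H^2(N)$ of square $-1$.
- If $N$ is a homology sphere, then $SW_Y=SW_{Y'}$.

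**(T3) Taubes** [Ta1, Ta2]. Let $(Y,\omega)$ be symplectic, with canonical spin$^c$ structure $\mathfrak s_\omega$. Use Taubes's chamber if $b^+=1$. Then $SW_Y(\mathfrak s_\omega)=\pm1$. If $A\ne0$ and $SW_Y(\mathfrak s_\omega+A)\ne0$, then $A$ is dual to a nonempty $J$-holomorphic curve for every compatible $J$, so $A\cdot\omega>0$. If $Y$ is minimal, then also $A^2\ge0$, since a generic $J$ has no irreducible curves of negative square.

**(T4) Torus surgery** [MMS]. Let $\Omega$ be a compact oriented four-manifold bounded by three-tori, with $b^+(\Omega)\ge1$. For primitive classes $\gamma_i$ in the first homology of these tori, let $\Omega(\gamma)$ be the filling by copies of $T^2\times D^2$ in which the $\gamma_i$ bound discs. For $\kappa\in H^2(\Omega;\mathbb Q)$ put
$$\Phi_\kappa(\gamma)=\sum_{c_1(\mathfrak s)|_\Omega=\kappa}SW_{\Omega(\gamma)}(\mathfrak s).$$
Use compatible homology orientations, and specify all chambers by one positive class in $H_2(\Omega)$. Then $\Phi_\kappa$ is linear in each $\gamma_i$.

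Note that if a core torus of the filling is rationally nonzero in homology, then $b^+(\Omega(\gamma))>1$. Indeed, that class has square zero and is orthogonal to a positive class.

**(T5) Minimality.** Consider a symplectic sum [G1] along surfaces of positive genus, neither a section of an $S^2$-bundle. It is minimal if neither complement contains an exceptional sphere [U]. Luttinger surgery preserves minimality [HL]. None of our summands will be an $S^2$-bundle.

We write $[x,y]=xyx^{-1}y^{-1}$. A *pair* $(Z,\Sigma)$ is a closed oriented four-manifold with a framed embedded surface of genus two. We write $Z^\circ$ for the exterior of $\Sigma$. The pair is *good* if $Z$ and $\Sigma$ are symplectic and $Z\setminus\Sigma$ contains no exceptional sphere.

## 3. The cap

Let $\Theta$ be a one-holed torus, and let $\alpha,\lambda$ be a basis of curves on $T^2$. Form
$$J=(T^2\times I)\cup(\Theta\times I)$$
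by gluing $\partial\Theta\times I$ to an annular neighbourhood of $\alpha$ in $T^2\times\{1\}$. For $n\ge0$, let $J_n$ be the Dehn filling of $T^2\times\{0\}$ along $\alpha-n\lambda$. Its boundary has genus two. It consists of $\Theta\times\{0\}$, $\Theta\times\{1\}$ and the complementary annulus in $T^2\times\{1\}$.

Take a base point on $\partial\Theta\times\{0\}$ and generators $x,y$ of $\pi_1\Theta$ with $[x,y]=\alpha$. Let $g$ be the loop $\lambda$, oriented to leave through the complementary annulus and return through the gluing annulus. Then
$$\pi_1J_n=\langle x,y,g\mid[x,y]=g^n\rangle,\qquad \pi_1\partial J_n=\langle x,y,x',y'\mid[x,y]=[x',y']\rangle, \tag{1}$$
and inclusion sends $x'\mapsto gxg^{-1}$ and $y'\mapsto gyg^{-1}$.

Given a pair $(Z,\Sigma)$ and a diffeomorphism $\Sigma\to\partial J_n$, define
$$X_n=Z^\circ\cup(S^1\times J_n),$$
identifying the meridian of $\Sigma$ with the $S^1$ factor. Then
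$$\chi(X_n)=\chi(Z)+2,\qquad\sigma(X_n)=\sigma(Z). \tag{2}$$
If $\pi_1Z^\circ$ maps trivially to $\pi_1X_n$, then (1) gives $\pi_1X_n=\mathbb Z/n$.

For $n=2m$, the parity of the exponent of $g$ defines double covers $\widehat J_n$ and $\widehat X_n$. The torus $T^2$ lifts to one torus, with basis $\alpha,\widehat\lambda$, where $\widehat\lambda$ covers $\lambda$ twice. So $\widehat J_{2m}$ is the filling of a fixed manifold along
$$\gamma_m=\alpha-m\widehat\lambda. \tag{3}$$
It is a solid torus with two copies of $\Theta\times I$ attached along annuli parallel to $\alpha$. Two cases will matter.

- **$m=1$.** Here $\alpha$ is a longitude of the solid torus, so $\widehat J_2\cong\Sigma\times I$. Thus $\widehat X_2$ is a fibre sum of two copies of $Z$ along $\Sigma$; this is the equivariant double of [SS, BSS]. If $(Z,\Sigma)$ is symplectic, so is $\widehat X_2$: use $\omega$ on one copy and whichever of $\pm\omega$ matches it on the other. If the pair is good, $\widehat X_2$ is minimal.
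- **$m=0$.** Here $\alpha$ bounds a meridian disc. So each boundary component of $\widehat J_0$ is homologous to a sum of two embedded tori, each meeting the core circle once.

## 4. Building blocks

The blocks in this section come from [AP, BK, FPS, G1]. We give the fundamental group calculations, since we need them in a form that works for all $n$.

Let $F$ be a torus with basis curves $u,v$. Let $M_\infty$ be the mapping torus of a Dehn twist along $v$. Let $s$ be the section through a point $p$ away from $u$ and from the support of the twist. Put $u$ in a fibre other than $F$, with the fibre framing and meridian $\eta$. For $k\in\mathbb Z$, let $M_k$ be the surgery on $u$ with slope $u+k\eta$.

Set $Q_k=S^1\times M_k$, and let $z$ be the class of the $S^1$ factor. The square-zero tori $S=S^1\times s$ and $F=\{1\}\times F$ meet once.

The exterior of $u$ in $F\times I$ is $u\times(\text{pair of pants})$. Let $v,v'$ be the bottom and top copies of $v$. With suitable orientations $\eta=v'v^{-1}$, and
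$$G_k:=\pi_1Q_k=\langle z\rangle\times\big\langle s,u,v,v'\ \big|\ [u,v]=[u,v']=1,\ sus^{-1}=uv,\ sv's^{-1}=v,\ u(v'v^{-1})^k=1\big\rangle. \tag{4}$$
In particular, $s$ and $z$ normally generate $G_k$.

The manifold $Q_\infty$ is symplectic, with $S$ and $F$ symplectic, and $H_1(Q_\infty)=\mathbb Z^3$. The torus $L=S^1\times u$ is Lagrangian. It meets the torus $L^*=\{-1\}\times(\text{mapping torus of }v)$ once, and both miss $S\cup F$. Luttinger surgery on $L$ gives $Q_1$. Since $M_1$ is again a torus bundle, $Q_1$ is aspherical and $G_1$ is solvable. Also $H_1(Q_1)=\mathbb Z^2$.

Define pairs $(B_j(k),\Sigma)$ for $j=1,2$, with $\chi=j$ and $\sigma=-j$.

- For $B_2(k)$, resolve the double point of $S\cup F$ and blow up two points of the resulting surface.
- For $B_1(k)$, take a product neighbourhood $D\times F$ of $F$ meeting $S$ in $D\times\{p\}$. It contains the braided torus $F'=\{(\varepsilon e^{i\theta};\varphi,2\theta)\}$ of [AP], which covers $F$ twice in the $v$ direction. Resolve one point of $S\cap F'$ and blow up the other.

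These pairs are symplectic for $k=1,\infty$. They are good for $k=1$: since $Q_1$ is aspherical, the only exceptional classes are those of the blow-ups, and these meet $\Sigma$ positively.

**Lemma 1.** *Let $k\in\mathbb Z$ and $B=B_j(k)$ with $j=1$ or $2$.*

1. *The meridian $\mu$ of $\Sigma$ is central in $\pi_1B^\circ$ and is a commutator, and $\pi_1B^\circ/\langle\mu\rangle=G_k$.*
2. *There is a diffeomorphism $\Sigma\to\partial J_n$, independent of $k$ and $n$, under which $x,y,x',y'$ map in $G_k$ to*
$$s,\qquad u^{-1}sz^{\pm1},\qquad u,\qquad u^{-1}sv^{d}$$
*for some integer $d$. The element $[x,y]$ maps to $v^{-1}$.*
3. *The push-offs of $x$ and $y$ generate $\pi_1B^\circ$.*

*Proof.* The surface $\Sigma$ is the connected sum of $S$ with $F$ or $F'$. So $\pi_1\Sigma$ has generators $a_1,b_1,a_2,b_2$ with relation $[a_1,b_1]=[a_2,b_2]$, mapping to $s,z^{\pm1},u,v^d$. Put $c=a_2^{-1}a_1$. The relation reads
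$$c\,b_1a_1^{-1}b_1^{-1}=b_2a_2^{-1}b_2^{-1}.$$
Conjugating it by $c^{\pm1}$ shows that $a_i\mapsto a_i$, $b_i\mapsto cb_i$ is an automorphism. Take $(x,y,x',y')=(a_1,cb_1,a_2,cb_2)$. By the Dehn–Nielsen theorem, a diffeomorphism realizes this choice. The image of $[x,y]$ is $su^{-1}s^{-1}u=v^{-1}$. This proves part 2.

By (4), the subgroup of $G_k$ generated by $x,y$ contains successively $s,v,v',u,z$. So it is all of $G_k$. For $j=2$, an exceptional sphere kills $\mu$, and the lemma follows.

Let $j=1$. We first show that $\langle\mu\rangle$ is normal. Let $F^\circ$ be $F$ minus a disc about $p$. The complement of $S\cup F'$ in $Q_k$ is, up to homotopy, the union of two pieces.

The first piece is the exterior of $S\cup F$. Cutting the exterior of $s$ in $M_k$ along $F^\circ$ gives $F^\circ\times I$ surgered along a nonseparating level curve. The group of this manifold is generated by its top and bottom surfaces. Regluing adds $s$, which conjugates top to bottom, and closing up the $S^1$ direction adds $z$. So the group of the first piece is generated by loops $u,v$ on a push-off of $F^\circ$ and loops $s,z$ on a push-off of $S$. Here $\mu=[u,v]$, and $s,z$ commute with $\mu$.

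The second piece, $(D\times F^\circ)\setminus F'$, is a bundle over $F^\circ$ whose fibre is a twice-punctured disc. It adds two meridians $m_1,m_2$, and $u,v$ normalize $\langle m_1,m_2\rangle$.

Resolving or blowing up the $i$th intersection point imposes $m_i=\mu^{\pm1}$ and adds no generator. Hence $\langle\mu\rangle$ is normal in $\pi_1B^\circ$, with quotient $\pi_1B=G_k$.

It follows that $x,y,\mu$ generate $\pi_1B^\circ$. Push-offs of loops in $\Sigma$ commute with $\mu$, so $\mu$ is central. Finally, $\langle x,y\rangle$ contains elements $u\mu^i$ and $v\mu^{i'}$, and hence their commutator $\mu$. ∎

**Lemma 2 (stabilization).** *Let $(Z,\Sigma)$ be a pair, and let $\Theta\subset\Sigma$ be a one-holed torus. There is a pair $(Z^+,\Sigma)$, obtained by fibre sum with a fixed minimal symplectic manifold, with*
$$\chi(Z^+)=\chi(Z)+4,\qquad\sigma(Z^+)=\sigma(Z),\qquad H_1((Z^+)^\circ)\cong H_1(Z^\circ).$$
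*It is good if $(Z,\Sigma)$ is. If $\pi_1\Theta\to\pi_1Z^\circ$ is onto, then $\pi_1(Z^+)^\circ\cong\pi_1Z^\circ$, compatibly with the maps from $\pi_1(\Sigma\times S^1)$.*

*Proof.* Choose parallel nonseparating curves $\ell_1,\ell_2\subset\Sigma\setminus\Theta$ and basis curves $q_1,q_2\subset T^2$. In $\Sigma\times T^2$, do Luttinger surgery on each $\ell_i\times q_i$ with slope $q_i+(\text{meridian})$. Sum the result with $Z$ along one fibre $\Sigma$, and keep another fibre as the new surface. The values of $\chi$ and $\sigma$ are immediate, and goodness follows from (T5).

Let $P$ be $T^2$ minus the two corresponding discs. Let $U$ be $Z^\circ\cup(\Sigma\times P)$ minus the two tori, based on $\partial Z^\circ$. Take a based simple loop $b\subset\Sigma$ meeting each $\ell_i$ once. Take a based simple loop $q\subset P$ meeting $q_1$ once and missing $q_2$. The torus $b\times q$ shows that a meridian of $\ell_1\times q_1$ equals $[b,q]$ in $\pi_1U$.

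Under the surjectivity hypothesis, $b$ equals a loop in $\Theta$. That loop commutes with $q$, since $\Theta\times P\subset U$. So this meridian is trivial, and by symmetry so is the other. Therefore $\pi_1U=\pi_1(Z^\circ\cup(\Sigma\times P))$. The surgeries kill exactly $q_1$ and $q_2$, leaving $\pi_1Z^\circ$.

The same argument works in $H_1$ without the hypothesis, since the meridians are commutators. ∎

**Lemma 3.** *For each $4\le c\le13$ there is a good pair with $\pi_1Z^\circ=1$, $b^+(Z)=1$ and $b^-(Z)=c$. For $c=9$, the exterior $Z^\circ$ contains a class of odd square.*

*Proof.* **The cases $4\le c\le9$.** Put $B_j=B_j(1)$ for $j=1,2$. Define two further pairs from $T^2\times S^2$, whose factors we call $T$ and $S_0$.

- For $B_4$, resolve the union of $S_0$ and two copies of $T$. Then blow up four points of the surface.
- For $B_3$, take $S_0$, a copy of $T$, and a braided torus in the class $2T$ disjoint from that copy. Resolve one intersection of $S_0$ with each torus. Blow up the remaining node and two more points of the surface.

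The exceptional classes of these manifolds are $e_i$ and $S_0-e_i$. All meet $\Sigma$ positively, so both pairs are good.

For each $1\le j\le4$ we now have $\chi(B_j)=j=-\sigma(B_j)$. The group $\pi_1B_j^\circ$ is a solvable quotient of $\pi_1\Sigma$ with abelianization $\mathbb Z^2$. For $j\ge2$ the meridian is trivial in it. Let $\Lambda_j\subset H_1(\Sigma)$ be the kernel of the map to $H_1(B_j^\circ)$. It is a primitive sublattice of rank two.

Any two such sublattices become complementary after applying a symplectic automorphism to one of them. To see this, use a symplectic basis $a_1,b_1,a_2,b_2$. A primitive rank-two sublattice can be moved to $\langle a_1,\ db_1+ra_2\rangle$ with $\gcd(d,r)=1$. Apply $b_1\mapsto b_1+b_2$, $a_2\mapsto a_2-a_1$, followed by an automorphism of $\langle a_2,b_2\rangle$. This gives $\langle a_1,\ db_1+a_2\rangle$. Likewise the other sublattice can be moved to $\langle b_1,\ d'a_1+b_2\rangle$, and these two together span $H_1(\Sigma)$.

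Let $Z$ be the symplectic sum of $B_i$ and $B_j$, where $j\ge2$, glued so that $\Lambda_i+\Lambda_j=H_1(\Sigma)$. Keep a parallel copy of $\Sigma$. Then $\pi_1Z^\circ$ is a perfect quotient of the solvable group $\pi_1B_i^\circ$, so it is trivial. The manifold $Z$ is minimal, with $b^+=1$ and $b^-=1+i+j$. This gives $c=4,\dots,9$. For $c=9$, the class $T-e_1$ in $B_4$ has square $-1$ and is orthogonal to $\Sigma$, so it is represented in $B_4^\circ$.

In the remaining cases $Z$ will be simply connected with an exceptional sphere meeting $\Sigma$ once, so $\pi_1Z^\circ=1$.

**The case $c=10$.** Sum $E(1)$ with $Q_1$ along a fibre and $S$. The result is simply connected and minimal with $b_2=10$, so it is neither rational nor ruled. A section of $E(1)$ and $F$ glue to a symplectic torus of square $-1$. Resolve its intersection with a fibre, and blow up one point of the resulting surface. The only exceptional class is the new one [Li], so the pair is good.

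**The cases $c=11,12,13$.** Let $f$ be the class of a generic anticanonical pencil on $\mathbb{CP}^2\#8\overline{\mathbb{CP}}{}^2$, so $f^2=1$.

- For $c=11$, take one smooth and two nodal members. Perturb them near the base point and resolve their three mutual intersections. Blow up the two nodes and one further point.
- For $c=12$, resolve two smooth members and blow up four points.
- For $c=13$, take a plane quartic with one node. Blow up the node and twelve further points.

With $K$ the canonical class and $h$ the line class, we obtain:

| $c$ | $[\Sigma]$ | identity |
|---|---|---|
| 11 | $3f-2e_1-2e_2-e_3$ | $\Sigma+3K=e_1+e_2+2e_3$ |
| 12 | $2f-e_1-\dots-e_4$ | $\Sigma+2K=e_1+\dots+e_4$ |
| 13 | $4h-2e_0-e_1-\dots-e_{12}$ | $\Sigma+K=(h-e_0-e_1)+e_1$ |

The right side of each identity is a sum of exceptional classes that meet $\Sigma$ positively. An exceptional class orthogonal to $\Sigma$ would be distinct from these, so it would pair nonnegatively with the right side. It would pair negatively with the left side. Hence there is none, and the pairs are good. ∎

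## 5. Two families

We define manifolds $X_{n,k}$ for $n\ge0$ and $k\in\mathbb Z\cup\{\infty\}$. The parameter $n$ enters only through $J_n$, and $k$ only through the surgery on $L$. For even $n$ they have double covers $\widehat X_{n,k}$ as in §3. We check three properties.

- **(P1)** $\pi_1X_{n,k}=\mathbb Z/n$ for all $n\ge1$ and $k\in\mathbb Z$.
- **(P2)** $\widehat X_{2,\infty}$ is symplectic, a lift of $\Sigma$ is symplectic, and the two lifts $L_1,L_2$ of $L$ are Lagrangian. The manifold $\widehat X_{2,1}$, obtained by Luttinger surgery on both, is minimal.
- **(P3)** $b_1(\widehat X_{2,\infty})\ge2$.

### Type I

Fix $j\in\{1,2\}$ and $r\ge0$. Stabilize $B_j(k)$ $r$ times, using the one-holed torus carrying $x,y$, and call the result $Z_k$. Put $X_{n,k}=Z_k^\circ\cup(S^1\times J_n)$, with the gluing of Lemma 1.

We prove (P1). By Lemmas 1 and 2, $\pi_1Z_k^\circ=\pi_1B_j(k)^\circ$. The element $\mu$ is central in the groups of both pieces, hence in $\pi_1X_{n,k}$. Modulo $\mu$, equation (1) and Lemma 1 give
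$$g^n=v^{-1},\qquad gsg^{-1}=u.$$
Both $g$ and $u$ commute with $v$, so $s$ does too. By (4), $v'=v$, and then $u=1$. Hence $s=1$, and $v=1$ follows from $sus^{-1}=uv$. Now $y'=1$, so $y=1$ and $z=1$.

Thus the image of $\pi_1Z_k^\circ$ in $\pi_1X_{n,k}$ lies in the abelian group $\langle\mu\rangle$. Since $\mu$ is a commutator in $\pi_1Z_k^\circ$, that image is trivial. This proves (P1).

Property (P2) follows from §3, because $(Z_1,\Sigma)$ is good. For (P3), the meridian is null-homologous in $Z_\infty^\circ$ and $H_1(Z_\infty^\circ)=\mathbb Z^3$. So Mayer–Vietoris gives $b_1(\widehat X_{2,\infty})\ge3+3-4$.

By (2), for $n\ge1$ and $k\in\mathbb Z$ these manifolds have
$$(b^+,b^-)=(2r,\ 2r+j). \tag{5}$$

### Type II

Fix $4\le c\le13$ and $r,l\ge0$. Stabilize the pair of Lemma 3 $r$ times, and form $X_n$ with any gluing. Let
$$R=S^1\times x\times\{\tfrac12\}\subset S^1\times\Theta\times I,$$
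where $x$ is now a simple curve in the interior of $\Theta$. Let $V_k$ be the fibre sum of $Q_k$ with $l$ copies of $E(1)$ along parallel copies of $S$. Let $X_{n,k}$ be the fibre sum of $X_n$ and $V_k$ along $R$ and $S$.

Both circle factors of $R$ can be pushed into the simply connected $Z^\circ$. The annulus $y\times I$ meets $R$ once and has boundary in $Z^\circ$. So the whole boundary of the exterior of $R$ is $\pi_1$-trivial in that exterior. Since $s,z$ normally generate $\pi_1V_k$, van Kampen's theorem gives (P1).

The two lifts of $R$ are Lagrangian tori in the neck $S^1\times I\times\Sigma$ of the minimal symplectic manifold $\widehat X_2$. They are homologically independent, because the lifts of $y\times I$ cap off to dual classes. A small perturbation of the form therefore makes both symplectic, with any prescribed orientations [G1, Lemma 1.6]. Summing with two copies of $V_\infty$ or $V_1$ and applying (T5) gives (P2).

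The nonseparating hypersurface $S^1\times(\text{mapping torus of }v)\subset Q_\infty$ misses $S$. Its two copies in $\widehat X_{2,\infty}$ are dual to the two copies of $u$, which gives (P3).

For $n\ge1$ and $k\in\mathbb Z$ these manifolds have
$$b^+=2+2r+2l,\qquad b^--b^+=c-1+8l. \tag{6}$$

## 6. Distinguishing the smooth structures

**Proposition 4.** *Fix a family of either type and an even $n\ge2$. Then $\|\widehat X_{n,k}\|\to\infty$ as $k\to\infty$, and $X_{n,k}$ is irreducible for all large $k$.*

*Proof.* All the double covers are fillings of one manifold $\Omega$ with three boundary components:
$$\widehat X_{2m,k}=\Omega(\gamma_m,\ u_1+k\eta_1,\ u_2+k\eta_2).$$
We write $\Sigma\subset\Omega$ for the lift in (P2).

**Step 1: identifying the cohomology groups.** In the simply connected manifold $\widehat X_{2,1}$, all three core tori are rationally null-homologous. The first is isotopic to $S^1\times\alpha$, which bounds $S^1\times\Theta$. Let $\Omega'$ be the exterior of the other two. By (P3), $b_1(\Omega')\ge2$. In the exact sequence
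$$H_2(\widehat X_{2,1};\mathbb Q)\to\mathbb Q^2\to H_1(\Omega';\mathbb Q)\to0,$$
the first map is intersection with those two cores, and it must vanish.

So the intersection form of $\Omega$ has rank $b_2(\widehat X_{2,1})$, and $b^+(\Omega)\ge1$. By (P1) and the Euler characteristic, this rank equals $b_2(\widehat X_{2m,k})$ for all $m\ge1$ and $k\in\mathbb Z$. Hence $H_2(\Omega;\mathbb Q)$ maps onto each $H_2(\widehat X_{2m,k};\mathbb Q)$, with kernel the radical of the form. Restriction therefore identifies all the groups $H^2(\widehat X_{2m,k};\mathbb Q)$ isometrically with one subspace $\mathcal H\subset H^2(\Omega;\mathbb Q)$.

For $\kappa\in\mathcal H$, let $\Phi_\kappa(m,k)$ be the sum in (T4). If $b^+(\Omega)=1$, use the chambers corresponding to Taubes's chamber on $\widehat X_{2,1}$. Put $P_\kappa(k)=\Phi_\kappa(1,k)$.

**Step 2: changing the order of the group.** We claim that
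$$\Phi_\kappa(m,k)=m\,P_\kappa(k)\qquad\text{whenever }\kappa\cdot\Sigma\ne0. \tag{7}$$
By §3, in $\widehat X_{0,k}$ the surface $\Sigma$ is homologous to a sum of two square-zero tori, each meeting the first core torus once. That core is therefore rationally nonzero, so $b^+(\widehat X_{0,k})>1$. Then (T1) gives $\Phi_\kappa(0,k)=0$. By (3) and (T4), $\Phi_\kappa(m,k)$ is affine in $m$. This proves (7).

**Step 3: growth in $k$.** Write $u_i+k\eta_i=(u_i+\eta_i)+(k-1)\eta_i$. By (T4), $P_\kappa$ is a polynomial of degree at most two in $k-1$.

Its nonconstant coefficients come from fillings in which some slope is $\eta_i$. These fillings have $b^+>1$, because $L_i$ meets a lift of $L^*$ once. So they have finitely many basic classes. The constant term is an integer bounded by $\|\widehat X_{2,1}\|$. Hence **only finitely many distinct polynomials $P_\kappa$ occur**.

Let $\kappa_0=c_1(\widehat X_{2,1},\omega)$. Then $\kappa_0\cdot\Sigma=-2$ and $P_{\kappa_0}(1)=\pm1$. The symplectic forms of $\widehat X_{2,1}$ and $\widehat X_{2,\infty}$ agree on $\Omega$. So the quadratic coefficient of $P_{\kappa_0}$ is the sum of $SW_{\widehat X_{2,\infty}}(\mathfrak s_\omega+A)$ over the classes $A$ that vanish rationally on $\Omega$.

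Such an $A$ is rationally dual to a combination of the three cores. One core is null-homologous and two are Lagrangian, so $A\cdot\omega=0$. By (T3), only $A=0$ contributes, and the quadratic coefficient is $\pm1$.

Now let $n=2m$. The torsion subgroup of $H^2(\widehat X_{n,k})$ has order $m$, so $\Phi_{\kappa_0}(m,k)$ has at most $m$ terms. By (7),
$$\|\widehat X_{n,k}\|\ge|P_{\kappa_0}(k)|\longrightarrow\infty .$$

**Step 4: irreducibility.** We adapt the reflection argument used in [BSS, BT]. Take $k$ so large that $P_{\kappa_0}(k)\ne0$ and distinct polynomials $P_\kappa$ take distinct values at $k$.

Suppose $X_{n,k}$ is reducible. A finite group is not a nontrivial free product, so $X_{n,k}=X'\#N$ with $N$ simply connected and $b_2(N)>0$. Then
$$\widehat X_{n,k}=\widehat X'\#N\#N,\qquad b^+(\widehat X')=2b^+(X')+1>0.$$
Since $SW_{\widehat X_{n,k}}\ne0$, (T2) shows that $N$ is negative definite. Choose a class of square $-1$ in each copy of $N$. The class $\kappa_0$ comes from a spin$^c$ structure on $\widehat X_{n,k}$, so it is odd on both.

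Reflect $\kappa_0$ in the first class, in the second, and in both, obtaining $\kappa_1,\kappa_2,\kappa_3$. For $i=1,2,3$ we have $(\kappa_i-\kappa_0)^2<0$, and (T2) gives $\Phi_{\kappa_i}(m,k)=\Phi_{\kappa_0}(m,k)$.

Since $\kappa_0=\kappa_1+\kappa_2-\kappa_3$, some $\kappa_i$ with $i\geq1$ is nonzero on $\Sigma$. For that $i$, (7) gives $P_{\kappa_i}(k)=P_{\kappa_0}(k)$. By the choice of $k$ the two polynomials are equal, so $P_{\kappa_i}(1)=\pm1$. This contradicts (T3) on the minimal symplectic manifold $\widehat X_{2,1}$, because $(\kappa_i-\kappa_0)^2<0$. ∎

### Proof of Theorem A

By (5), Type I realizes every even $a\ge0$ with $b-a\in\{1,2\}$. For even $a\ge2$, let $c$ run from $4$ to $13$ and $l$ from $0$ to $a/2-1$ in (6). This realizes every $b$ with $3\le b-a\le4a+4$.

The intersection form is automatically odd unless $8\mid b-a$. That happens only for $c=9$, where Lemma 3 supplies a class of odd square. So each $X_{n,k}$ is homeomorphic to $R_{a,b}(n)$.

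A diffeomorphism between two members of a family preserves orientation, since the signature is nonzero. It also lifts to the unique connected double covers. Proposition 4 therefore gives infinitely many irreducible diffeomorphism types in the stated range.

For larger $b$, blow up. This blows up the double cover twice each time, which does not decrease $\|\cdot\|$ by (T2). ∎

### Proof of Corollary B

Orient the manifold so that $a<b$. If $a$ is even, apply Theorem A.

The case of odd $a$ is known. Akhmedov–Park [AP] construct simply connected manifolds with $(b^+,b^-)=(a,a+1)$ and unbounded Seiberg–Witten values. Sum these with $L_n\#(b-a-1)\overline{\mathbb{CP}}{}^2$ and apply (T2).

Finally, nonzero definite forms of smooth four-manifolds are odd by Donaldson's theorem. ∎

## 7. Proof of Theorem C

We use Gompf's infinite order cork [G2, Theorem 1.2, its proof, and the remarks in §2]. It is a contractible manifold $C\subset E(2)$, built from one handle of each index $0,1,2$, with a diffeomorphism $f$ of $\partial C$. It has the following properties.

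- The map $f$ extends to a homeomorphism of $C$.
- Regluing $C$ by $f^k$ is surgery on a fixed torus in $\partial C$, with slope the meridian plus $k$ times a fixed curve.
- The resulting manifold $E(2)_k$ is Fintushel–Stern knot surgery on $E(2)$ using the $k$-twist knot.

Suppose $C$ is embedded, with either orientation, in a closed oriented $Y$ with $H_1(Y)=0$ and $b^+(Y)>1$. Let $Y_k$ be the result of regluing by $f^k$. The surgery takes place inside a contractible neighbourhood of $C$. So the groups $H^2(Y_k)$ are canonically identified, the core tori are null-homologous, and each sum in (T4) has a single term. Identifying spin$^c$ structures with characteristic classes, we conclude:
$$\text{if }SW_Y(\kappa)=0,\quad\text{then}\quad SW_{Y_k}(\kappa)=\pm k\,SW_{Y_1}(\kappa). \tag{8}$$

**Proposition 5.** *There are compact oriented smooth four-manifolds $W_k$, for $k\ge1$, with a common connected boundary and the following properties.*

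1. *They are homeomorphic relative to the boundary and homotopy equivalent to $T^2$.*
2. *$W_k$ embeds in $E(2)_k$, and some class $\kappa$ with $SW_{E(2)_k}(\kappa)=\pm k$ is nonzero on $H_2(W_k)$.*
3. *$W_k$ embeds smoothly in an integral homology four-sphere.*
4. *Suppose $W_k$ is smoothly embedded, with either orientation, in a closed oriented $Z$ with $H_1(Z)=0$ and $b^+(Z)>1$. If a characteristic class $\kappa$ is nonzero on $H_2(W_k)$, then $k$ divides $SW_Z(\kappa)$.*

*Proof.* By the knot surgery formula [FS2], there is a class $\kappa\ne0$ with $SW_{E(2)_1}(\kappa)=\pm1$. The only basic class of $E(2)$ is $0$. So (8) gives $SW_{E(2)_k}(\kappa)=\pm k$.

Diffeomorphisms of $E(2)$ act transitively, up to sign, on the primitive classes of square zero [Ma]. These classes span $H_2(E(2))$ and include the elliptic fibre. Hence there is an embedded square-zero torus $T\subset E(2)$ with $\kappa\cdot T\ne0$.

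We enlarge $C\cup T$ to a manifold homotopy equivalent to $T$, by the handle argument familiar from proofs of the cork theorem.

Isotope $T$ to meet $C$ in parallel cocores of its 2-handle. The intersection is nonempty, by (T1) applied to $E(2)_1$. The union of $C$ with a tubular neighbourhood $\nu T$ has only handles of index at most two. Since $C$ is contractible, this union is homotopy equivalent to the wedge of $T$ with some circles.

Extend its handle decomposition over $E(2)$ with no new 0-handles. Let $W'$ be the union together with all the new 1-handles. Then $W'\simeq T\vee\bigvee_{i=1}^rS^1$ for some $r$, and $\pi_1\partial W'\to\pi_1W'$ is onto. Since $E(2)$ is simply connected, the attaching circles of the remaining 2-handles normally generate $\pi_1W'$.

Introduce $r$ cancelling pairs of 2- and 3-handles. Slide the new 2-handles over the remaining ones until their attaching circles are homotopic in $W'$ to the $r$ wedge circles. Let $W$ be the union of $W'$ with these $r$ handles, thickened slightly. Then $C$ and $\nu T$ lie in the interior of $W$, and $T\hookrightarrow W$ is a homotopy equivalence.

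Let $W_k$ be obtained from $W$ by regluing $C$ by $f^k$. Parts 1 and 2 follow at once.

For part 3, put $U=W\setminus\operatorname{int}\nu T$. By excision and duality, $U$ is a homology cobordism from $T^3$ to $\partial W$. Write $S^4=(T^2\times D^2)\cup Q$, where $Q$ is the exterior of an unknotted torus. Inserting the double of $U$ does not change homology, so
$$\nu T\cup U\cup(-U)\cup Q$$
is a homology sphere containing $W$. Regluing $C$ gives a homology sphere containing $W_k$.

For part 4, let $Y$ be obtained from $Z$ by replacing $W_k$ with $W$, so that $Z=Y_k$. The torus $T\subset Y$ has square zero and $\kappa\cdot T\ne0$. So $SW_Y(\kappa)=0$ by (T1), and (8) applies. ∎

### The reflection construction

Choose a flag-no-square triangulation of $\partial W$; one exists by [PS]. Let $\Gamma$ be the associated right-angled Coxeter group. Let $D_k=(\Gamma\times W_k)/\!\sim$ be the Davis reflection manifold with chamber $W_k$. We use the following facts from [DHHRS, §3 and Lemma 5.3], which are also recalled in [B, §2].

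- **(D1)** $D_k$ is an oriented smooth manifold on which $\Gamma$ acts smoothly, properly and cocompactly. Each Coxeter generator reverses orientation.
- **(D2)** $D_k$ is exhausted by finite unions of chambers, each a boundary connected sum of its chambers $\pm W_k$. This identification is PL, and hence smooth in dimension four. In particular, $D_k$ is aspherical and $H_2(D_k)$ is the direct sum of the second homology groups of the chambers.
- **(D3)** Since $\pi_1W_k=\mathbb Z^2$ and the triangulation is flag-no-square, $\pi_1D_k$ is a characteristic subgroup of $\pi_1(D_k/\Gamma_0)$ for every torsion-free subgroup $\Gamma_0\subset\Gamma$ of finite index.

By Proposition 5(1), the manifolds $D_k$ are $\Gamma$-equivariantly homeomorphic.

**Lemma 6.** *If $k,l\ge1$ and $D_k$ is diffeomorphic to $D_l$, with either orientation, then $k=l$.*

*Proof.* By (D2), a diffeomorphism embeds $W_k$ in a finite boundary sum $P$ of copies of $\pm W_l$. A generator of $H_2(W_k)$ has a nonzero component in some summand of $P$. Orient $P$ so that this summand is $+W_l$.

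Embed that summand in $E(2)_l$ using Proposition 5(2). Embed every other summand in a suitably oriented homology sphere using Proposition 5(3). Together these give an embedding
$$P\subset Z=E(2)_l\,\#\,(\text{a homology sphere}).$$
By (T2), the class $\kappa$ of Proposition 5(2) satisfies $SW_Z(\kappa)=\pm l$. It is nonzero on the second homology of the chosen summand and zero on that of the others. So it is nonzero on $H_2(W_k)$. Proposition 5(4) gives $k\mid l$. By symmetry, $l\mid k$. ∎

Let $\Gamma_0\subset\Gamma$ be torsion-free of finite index. The quotients $D_k/\Gamma_0$ are closed, smooth, aspherical and pairwise homeomorphic. By (D3), a diffeomorphism $D_k/\Gamma_0\to D_l/\Gamma_0$ lifts to a diffeomorphism $D_k\to D_l$. So by Lemma 6 the quotients are pairwise nondiffeomorphic.

It remains to choose $\Gamma_0$, which we do as in [B]. Let $\rho\colon\Gamma\to(\mathbb Z/2)^V$ be the abelianization, where $V$ is the vertex set of the triangulation. Let $w$ be a sum of five distinct basis vectors, and put $\Gamma_0=\rho^{-1}\{0,w\}$.

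A nontrivial torsion element of $\Gamma$ is conjugate to a product of distinct generators spanning a simplex. Its image under $\rho$ therefore has between one and four nonzero coordinates. So $\Gamma_0$ is torsion-free. It contains a product of five reflections, so $D_k/\Gamma_0$ is nonorientable.

The orientation double cover is $D_k/\ker\rho$, and the same argument applies to it. This proves Theorem C. ∎
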